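\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{remark}{Remark}

\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\fre}{\mathfrak{e}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frB}{\mathfrak{B}}
\newcommand{\frW}{\mathfrak{W}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\res}{Res}

\begin{document}

\title[Divergence of orthogonal polynomial expansions]{Almost Everywhere Divergence of Orthogonal Polynomial Expansions}
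\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carleson's theorem is shown to fail for general orthogonal polynomials. For a generic measure $\mu$ on an interval or on the unit circle, some continuous function has an orthogonal polynomial expansion that diverges $\mu$-almost everywhere. Neither Ces\`aro nor Abel summation restores convergence.

The failure is nearly as bad as for arbitrary orthonormal systems: the factor $\log^2 n$ in the Menshov--Rademacher theorem cannot be replaced by anything that is $o((\log n/\log\log n)^2)$. We also find a smooth weight, positive inside an interval, whose maximal partial sum operator is not of weak type $(2,2)$. The examples are built from finite gap spectral measures with prescribed anti-bound states.
\end{abstract}

\maketitle

\section{Introduction}\label{sIntro}

\subsection{Preliminaries}

Let $\mu$ be a probability measure with compact infinite support on the real line or on the unit circle $\partial\bbD$. Let $p_0,p_1,\ldots$ be its orthonormal polynomials, $\deg p_n=n$. For $f\in L^2(\mu)$ put
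\begin{equation*}
\hat f(n)=\int f\,\overline{p_n}\,d\mu,\qquad S_nf=\sum_{i<n}\hat f(i)p_i,\qquad S_N^*f=\max_{n\le N}|S_nf|.
\end{equation*}
On the line, $\mu$ is the spectral measure of a Jacobi matrix, and $\sum \hat f(n)p_n$ is the associated eigenfunction expansion.

The sums $S_nf$ converge in $L^2(\mu)$. Luzin's problem for orthogonal polynomials asks whether they also converge $\mu$-almost everywhere. For Lebesgue measure on the circle and for the Chebyshev weight they do, by Carleson's theorem~\cite{Car}. In these cases $\sup_n|S_nf|$ is moreover bounded in $L^2$ by a multiple of $\|f\|$, see Hunt~\cite{Hunt}.

For a general measure one has the Menshov--Rademacher theorem, which holds for every orthonormal system (see~\cite{KS}). It says that
\begin{equation}\label{MRmax}
\|S_N^*f\|_{L^2(\mu)}\le C\log N\,\|f\|_{L^2(\mu)},\qquad N\ge2,
\end{equation}
and that $S_nf$ converges almost everywhere if
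\begin{equation}\label{weyl}
\sum_{n}\omega(n)|\hat f(n)|^2<\infty
\end{equation}
with $\omega(n)=\log^2(n+2)$.

Orthogonal polynomials are very special orthonormal systems. They obey a short recurrence, and the Christoffel--Darboux formula writes $S_n$ in terms of Cauchy integrals. It is therefore natural to ask whether one of the following holds for every $\mu$:
\begin{itemize}
\item[$(Q_1)$] $S_nf$ converges $\mu$-a.e.\ for each $f\in L^2(\mu)$;
\item[$(Q_2)$] $S_nf$ converges $\mu$-a.e.\ under~\eqref{weyl} with $\omega(n)=\log(n+2)$, as in the Kolmogorov--Seliverstov--Plessner theorem, or at least with some power of the logarithm smaller than $2$;
\item[$(Q_3)$] the Ces\`aro means of $S_nf$ converge $\mu$-a.e.\ for each $f\in L^2(\mu)$.
\end{itemize}
We show that all three statements are false, even for continuous $f$.

\subsection{Results overview}\label{ssResults}

Let $K$ be $[-2,2]$ or $\partial\bbD$. Our main result is Theorem~\ref{thmDiv}. It gives a dense $G_\delta$ set of probability measures $\mu$ on $K$ with the following property. Whenever
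\begin{equation}\label{small}
0\le\omega(n)=o\left(\Big(\frac{\log n}{\log\log n}\Big)^2\right),
\end{equation}
some continuous function satisfies~\eqref{weyl} and has $\sup_n|S_nf|=\infty$ $\mu$-almost everywhere. This disproves $(Q_1)$ and $(Q_2)$.

Theorem~\ref{thmSum} disproves $(Q_3)$. It applies to any regular row-finite summation method fixed in advance, and so to any fixed subsequence of the partial sums.

These generic measures are singular. For weights we show that the maximal inequality fails. By Theorem~\ref{thmGap} and Corollary~\ref{corConst}, the factor $\log N$ in~\eqref{MRmax} cannot be lowered below $c\log N/\log\log N$ uniformly over weights. Theorem~\ref{thmSmooth} gives a single $C^\infty$ weight, positive on $(-2,2)$, for which even the weak type $(2,2)$ inequality is false.

Two questions are not decided here. One is the exact order of the best multiplier, which lies between $(\log n/\log\log n)^2$ and $\log^2n$. The other is whether divergence on a set of positive measure can occur for an absolutely continuous $\mu$.

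The weights in Section~\ref{sGap} take their form from Kozhan's solution~\cite{Koz} of the inverse resonance problem. Let $\fre=\Delta^{-1}([-2,2])$ be the essential spectrum of a periodic Jacobi matrix with discriminant $\Delta$ and all gaps open. Let $r$ be the monic polynomial with simple zeros at the band edges. By~\cite[Thm~3.3]{Koz}, the eventually periodic matrices with essential spectrum $\fre$ have spectral measures
\begin{equation}\label{kozhan}
\frac{\sqrt{|r(x)|}}{|a(x)|}1_{\fre}(x)\,dx+2\pi\sum_j\Big|\res_{z=E_j}\frac{\sqrt{r(z)}}{a(z)}\Big|\,\delta_{E_j}.
\end{equation}
Here $a$ is a real polynomial whose sign alternates from band to band. Its zeros, the singularities, are the eigenvalues $E_j$ and the resonances. Real resonances are called anti-bound states. It is shown in~\cite{Koz} that the singularities can be prescribed at will, subject to sign and interlacing rules, and that the masses are then canonical: they are residues.

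When the bands are very thin, the residues of $1/(a\sqrt r)$ govern the masses of the bands themselves. Three steps of our construction can be described in these terms.
\begin{itemize}
\item Moving $a$ from the denominator of the weights to the numerator reverses the order of a finite system of orthogonal polynomials.
\item Pulling a measure back by the discriminant of a thin set gives, in the limit, the tensor product of two systems.
\item With $p$ bands, the anti-bound states give the bands any masses we like. The band lengths then remain free to shape the polynomials of degrees $p,\ldots,2p-1$. This lets us put most of the measure where the partial sums are large.
\end{itemize}
In this limit the facts we need become elementary identities, and we prove them directly. The large partial sums come from a tensor product in which a martingale basis alternates with its own reversal.

Section~\ref{sPrelim} sets up the notation, and Section~\ref{sFinite} constructs the finite systems. Section~\ref{sGap} realizes them by weights of the form~\eqref{kozhan}. Divergence is proved in Section~\ref{sDiv} for partial sums and in Section~\ref{sSum} for summation methods. Section~\ref{sApp} treats smooth weights.

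\subsection{Historical discussion}

Menshov proved that $\log^2n$ is the best multiplier for general orthonormal systems, see~\cite{KS}. He later built divergent systems that consist of polynomials~\cite{Men}, and Leindler~\cite{Lei} developed this further. In those systems the $n$-th function is not required to have degree $n$, so they are not the orthogonal polynomials of a measure. The divergence theorems of Ul'yanov and Olevskii (see~\cite{Ole}) do not apply either, since they rearrange the system.

For orthogonal polynomials proper, Alexits~\cite{Ale50} noted in 1950 how little was known about almost everywhere convergence and summability without restrictive assumptions on the weight. His book~\cite{Ale61} collects the classical results. Freud~\cite{Fre} obtained Ces\`aro summability from the bound $\sum_{i<n}p_i(x)^2=O(n)$, and M\'at\'e--Nevai~\cite{MN} proved this bound almost everywhere in the Szeg\H{o} class. Carleson's theorem has been carried over to particular families, such as the generalized Jacobi weights (Badkov~\cite{Bad}). In the Szeg\H{o} class, $(Q_1)$ is tied to the nonlinear Carleson problem; see Muscalu--Tao--Thiele~\cite{MTT} and the recent paper of Bessonov--Nicolau~\cite{BN}. Our examples say nothing about that class. Mnatsakanyan~\cite{Mna} studied the analogous maximal operator for orthogonal rational functions. We are not aware of an earlier measure for which any of $(Q_1)$--$(Q_3)$ fails.

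Several ingredients below are old. The reversal of a finite system of orthogonal polynomials is in de~Boor--Saff~\cite{dBS}. Orthogonal polynomials under polynomial mappings were studied by Bessis--Moussa~\cite{BM} and Geronimo--Van Assche~\cite{GvA}. The addition of a point mass goes back to Uvarov~\cite{Uva}. The vector in Lemma~\ref{lemGeom} is the usual near-extremizer for the inequalities of Hardy and Doob. Baire category arguments over spectral measures follow Simon~\cite{Sim}, and those over functions are the classical condensation of singularities.

\section{Preliminaries}\label{sPrelim}

\subsection{Stability of partial sums}

Let $\calP_n$ be the space of polynomials of degree less than $n$. On the line all functions are taken to be real. Suppose that a finite measure $\mu$ has compact support containing at least $N$ points. Then for $n\le N$ the orthogonal projection $S_n=S_n^\mu$ of $L^2(\mu)$ onto $\calP_n$ is defined, and we regard $S_nf$ as a polynomial.

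\begin{lemma}\label{lemStab}
Let $\rho_\veps\to\rho$ weakly, where these are finite measures on a compact metric space $\Omega$.
\begin{itemize}
\item[(a)] Let $f_\veps\to f$ and $v_{i,\veps}\to v_i$ $(0\le i<n)$ in $C(\Omega)$, with the $v_i$ linearly independent in $L^2(\rho)$. Then the $v_{i,\veps}$ are eventually independent in $L^2(\rho_\veps)$. The projection of $f_\veps$ onto their span in $L^2(\rho_\veps)$ converges, uniformly on $\Omega$, to the projection of $f$ onto $\spn\{v_i\}$ in $L^2(\rho)$.
\item[(b)] If real functions $g_\veps$ converge to $g$ in $C(\Omega)$, then $\liminf\rho_\veps\{g_\veps>t\}\ge\rho\{g>t\}$ for every $t$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), the Gram matrices converge to an invertible matrix, and the inner products $\langle f_\veps,v_{i,\veps}\rangle$ converge. Hence the coefficients of the projections converge. In (b), for $t'>t$ the set $\{g_\veps>t\}$ eventually contains the open set $\{g>t'\}$. Use weak convergence and let $t'\downarrow t$.
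\end{proof}

In particular, among measures on a fixed compact set, those with at least $N$ points in their support form a weakly open set. For a fixed continuous $f$, the polynomials $S^\mu_nf$, $n\le N$, depend continuously on $\mu$ in this set, and $\mu\{S_N^*f>t\}$ is lower semicontinuous.

\subsection{Singularities and canonical weights}

If the bands of $\fre$ shrink to points $c_1<\dots<c_p$, then $\sqrt r$ turns into
\begin{equation}\label{P}
P(z)=\prod_{j=1}^p(z-c_j).
\end{equation}
The next lemma says that one anti-bound state per gap suffices to produce arbitrary weights.

\begin{lemma}\label{lemCanon}
For any $w_1,\ldots,w_p>0$ there is a real polynomial $a$ of degree $p-1$, with one zero in each interval $(c_j,c_{j+1})$, such that
\begin{equation}\label{canon}
w_j=\res_{z=c_j}\frac1{a(z)P(z)}=\frac1{a(c_j)P'(c_j)}.
\end{equation}
It satisfies
\begin{equation}\label{residues}
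\sum_{j=1}^pw_j\,a(c_j)Q(c_j)=0\quad\mbox{for all }Q\in\calP_{p-1}.
\end{equation}
\end{lemma}

\begin{proof}
Define $a\in\calP_p$ by interpolation from~\eqref{canon}. Then $a(c_j)$ has the sign $(-1)^{p-j}$ of $P'(c_j)$. This locates the zeros and fixes the degree. The sum in~\eqref{residues} is the sum of all residues of $Q/P$, and it vanishes because $Q/P=O(z^{-2})$ at infinity.
\end{proof}

\subsection{Admissible bases}

Let $X$ be a set of $N$ points. A \emph{basis} on $X$ will mean an ordered orthonormal basis $(u_n)_{n=0}^{N-1}$ of the real space $\ell^2(X)$. We write $\Pi_n$ for the projection onto $\spn\{u_i:i<n\}$, and $e_\xi$ for the unit vector at $\xi\in X$.

\begin{definition}
A basis is polynomial if there are an injective function $x:X\to\bbR$ and a nowhere vanishing function $h:X\to\bbR$, called its data, such that
\[
\spn\{u_i:i<n\}=\{h\,Q(x):Q\in\calP_n\}\quad\mbox{for all }n\le N.
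\]
A basis is admissible if it is a limit of polynomial bases on $X$.
\end{definition}

For a polynomial basis, $u_0$ is a multiple of $h$. Put $\sigma=\sum_\xi u_0(\xi)^2\delta_{x(\xi)}$. Then $\varphi\mapsto u_0\,\varphi(x)$ is a unitary map of $L^2(\sigma)$ onto $\ell^2(X)$ that carries $S_n^\sigma$ to $\Pi_n$. Every finitely supported probability measure on $\bbR$ arises in this way.

\begin{lemma}\label{lemCrit}
Let $(u_n)$ be a basis on $X$. For small $\veps>0$, let $x_\veps$ be injective, let $h_\veps$ vanish nowhere, and let $Q_{n,\veps}\in\calP_{n+1}$. Suppose that $h_\veps Q_{n,\veps}(x_\veps)\to v_n$ as $\veps\to0$, and that
\[
\spn\{v_i:i<n\}=\spn\{u_i:i<n\}\quad\mbox{for all }n\le N.
\]
Then $(u_n)$ is admissible.
\end{lemma}

\begin{proof}
The $v_n$ are linearly independent, hence so are the vectors $h_\veps Q_{n,\veps}(x_\veps)$ for small $\veps$. The Gram--Schmidt process turns the latter into polynomial bases, and these converge to $(\pm u_n)$. Changing signs of the vectors of a polynomial basis keeps it polynomial.
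\end{proof}

\section{Finite systems}\label{sFinite}

\subsection{Three operations}

\begin{lemma}\label{lemOps}
Let $(u_n)_{n<N}$ and $(v_i)_{i<M}$ be admissible bases on $X$ and $Y$. Then the following bases are admissible:
\begin{itemize}
\item[(a)] the reversed basis $u_{N-1},\ldots,u_0$ on $X$;
\item[(b)] the basis on $X\times Y$ whose vector number $nM+i$ is $u_n\otimes v_i$;
\item[(c)] for $0\le q\le N$, the basis $u_0,\ldots,u_{q-1},e_*,u_q,\ldots,u_{N-1}$ on $X\cup\{*\}$, where $*$ is a new point at which all $u_n$ vanish.
\end{itemize}
\end{lemma}

\begin{proof}
The operations are continuous and admissible bases form a closed set. So we may assume that $(u_n)$ and $(v_i)$ are polynomial, with data $(x,h)$ and $(y,g)$.

\smallskip
(a) Apply Lemma~\ref{lemCanon} to the points $x(\xi)$ and the weights $h(\xi)^2$. By~\eqref{residues}, the spaces
\[
\{h\,a(x)Q(x):Q\in\calP_n\}\quad\mbox{and}\quad\{h\,Q(x):Q\in\calP_{N-n}\}
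\]
are orthogonal. Their dimensions are $n$ and $N-n$. Hence the first is spanned by $u_{N-1},\ldots,u_{N-n}$, and the reversed basis is polynomial with data $(x,h\,a(x))$.

\smallskip
(b) Let $P$ be the monic polynomial whose zeros are the $M$ values of $y$, and put $\Delta_\veps=P/\veps$. On $X\times Y$ define
\[
z_\veps(\xi,\eta)=y(\eta)+\frac{\veps\,x(\xi)}{P'(y(\eta))}.
\]
This function is injective for small $\veps$, and $\Delta_\veps(z_\veps(\xi,\eta))\to x(\xi)$. The polynomial $\Delta_\veps(z)^nz^i$ has degree $nM+i$, and
\[
(h\otimes g)\,\Delta_\veps(z_\veps)^nz_\veps^i\to(hx^n)\otimes(gy^i).
\]
Now $hx^n$ is a nonzero multiple of $u_n$ modulo $u_0,\ldots,u_{n-1}$, and $gy^i$ is a nonzero multiple of $v_i$ modulo $v_0,\ldots,v_{i-1}$. So the limit is a nonzero multiple of $u_n\otimes v_i$ modulo the preceding tensors. Lemma~\ref{lemCrit} applies.

\smallskip
(c) Extend the data by $x(*)=1/\veps$ and $h(*)=\veps^{q-1/2}$. Take
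\[
Q_{n,\veps}(z)=\begin{cases}z^n,&n<q,\\ \veps^{1/2}z^q,&n=q,\\ z^{n-1}(1-\veps z),&q<n\le N.\end{cases}
\]
The limits in Lemma~\ref{lemCrit} are $hx^n$, $e_*$ and $hx^{n-1}$ respectively, where the first and the last are extended by zero to $*$.
\end{proof}

\subsection{A basis with large partial sums}

Fix $m\ge2$ and $0<\alpha<1$, and put $\beta=\sqrt{1-\alpha^2}$. On $\{1,\ldots,m\}$ define $b_m=e_m$ and
\begin{equation}\label{geom}
b_j=\beta e_j+\alpha b_{j+1},\qquad u_j=\alpha e_j-\beta b_{j+1}\qquad(1\le j<m).
\end{equation}
Finally set $u_0=b_1$. Each step in~\eqref{geom} is an orthogonal transformation of the orthonormal pair $e_j,b_{j+1}$. Therefore $(u_n)_{n<m}$ is a basis. It is the martingale difference basis of a truncated geometric distribution.

\begin{lemma}\label{lemGeom}
The basis $(u_n)_{n<m}$ is admissible. Let $G(j)=1$ for $j<m$ and $G(m)=\beta/(1-\alpha)$. Then for $1\le j<m$,
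\begin{equation}\label{three}
\sum_{n<j}\langle G,u_n\rangle u_n(j)=1+\alpha,\quad\ \langle G,u_j\rangle u_j(j)=-\alpha,\quad\ \sum_{n>j}\langle G,u_n\rangle u_n(j)=0.
\end{equation}
\end{lemma}

\begin{proof}
Take $h=b_1$, which is positive. Let $x_\veps(j)=\veps^j$ and $Q_{n,\veps}(z)=\prod_{i=1}^n(1-z/\veps^i)$. Then $Q_{n,\veps}(\veps^j)$ vanishes for $j\le n$ and tends to $1$ for $j>n$. So $hQ_{n,\veps}(x_\veps)\to\alpha^nb_{n+1}$. Since $\spn\{b_j,u_j\}=\spn\{b_j,b_{j+1}\}$, we have $\spn\{b_1,\ldots,b_n\}=\spn\{u_0,\ldots,u_{n-1}\}$. Admissibility follows from Lemma~\ref{lemCrit}.

Downward induction gives $\langle G,b_j\rangle=\beta/(1-\alpha)$ for all $j$. Hence
\[
\langle G,u_j\rangle=\alpha-\frac{\beta^2}{1-\alpha}=-1,\qquad 1\le j<m.
\]
Also $u_j(j)=\alpha$, and $u_n(j)=0$ for $n>j$. This proves the last two formulas in~\eqref{three}. The first follows because the three quantities add up to $G(j)=1$.
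\end{proof}

\begin{lemma}\label{lemBig}
Let $k\ge2$ be an integer and $p=k^{6k}$. There are a polynomial basis on a set $X$ of $p$ points, a unit vector $F\in\ell^2(X)$ with positive entries, and a set $X_0\subset X$ such that
\begin{equation}\label{big}
\sum_{\xi\in X_0}F(\xi)^2>1-\frac4k,\qquad\max_{n\le p}|\Pi_nF(\xi)|>\frac k2\,F(\xi)\quad\mbox{for all }\xi\in X_0.
\end{equation}
\end{lemma}

\begin{proof}
Take $m=k^3$ and $\alpha=1-1/k$ in Lemma~\ref{lemGeom}. Let $X=\{1,\ldots,m\}^{2k}$ and $X_0=\{1,\ldots,m-1\}^{2k}$. Form the tensor product of $2k$ copies of $(u_n)$. In the odd-numbered factors keep the original order, and in the even-numbered factors reverse it. Order the product lexicographically. By Lemma~\ref{lemOps}(a),(b) this basis is admissible.

Let $H=G^{\otimes2k}$ and $F=H/\|H\|$. We have $G(m)^2=2k-1$ and $\|G\|^2\ge m$. Therefore
\[
\sum_{\xi\notin X_0}F(\xi)^2\le2k\,\frac{2k-1}{m}<\frac4k.
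\]

Fix $\xi=(j_1,\ldots,j_{2k})\in X_0$, so that $H(\xi)=1$. Let $n$ be the position of $u_{j_1}\otimes\dots\otimes u_{j_{2k}}$ in the basis. Group the vectors that precede it according to the first factor $l$ in which they differ from it. The contribution of group $l$ to $\Pi_nH(\xi)$ is a product over the factors, which we evaluate by~\eqref{three}:
\begin{itemize}
\item each factor before the $l$-th gives $-\alpha$;
\item the $l$-th factor gives $1+\alpha$ if $l$ is odd, and $0$ if $l$ is even;
\item each factor $i>l$ is summed over the whole basis and gives $G(j_i)=1$.
\end{itemize}
Thus
\[
\Pi_nH(\xi)=(1+\alpha)\sum_{i=0}^{k-1}\alpha^{2i}=\frac{1-\alpha^{2k}}{1-\alpha}\ge(1-e^{-2})k>\frac k2.
\]
So~\eqref{big} holds for an admissible basis. It consists of finitely many strict inequalities, so it also holds for a nearby polynomial basis.
\end{proof}

\begin{remark}
Without the reversals the same computation gives $(1+\alpha)\sum_{l}(-\alpha)^{l-1}$, which is bounded. The reversals delete the negative terms of this sum.
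\end{remark}

\section{Finite gap weights}\label{sGap}

\begin{theorem}\label{thmGap}
Let $0<\delta<1$, let $k\ge16/\delta$ be an integer, and put $p=k^{6k}$. There are
\begin{itemize}
\item a union $\fre$ of $p$ disjoint compact intervals, whose endpoints are the zeros of a monic polynomial $r$ of degree $2p$;
\item a real polynomial $a$ of degree $p-1$, with one zero in each gap of $\fre$, for which
\[
d\mu(x)=\frac{\sqrt{|r(x)|}}{|a(x)|}1_\fre(x)\,dx
\]
is a probability measure;
\item a polynomial $f\in\calP_{2p}$ with $|f|<2$ on $\fre$,
\end{itemize}
such that
\begin{equation}\label{gap}
\mu\{S_{2p}^*f>\delta k/4\}>1-\delta.
\end{equation}
\end{theorem}

\begin{remarks}
1. The measure has the form~\eqref{kozhan}, with $p-1$ anti-bound states and no eigenvalues. The set $\fre$ need not be the spectrum of a periodic matrix.

2. By Lemma~\ref{lemStab}, \eqref{gap} remains true, with the same $f$, for all measures on a fixed compact neighbourhood of $\fre$ that are weakly close to $\mu$. We will use this for finitely supported measures on $\fre$ and for measures with smooth densities.
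\end{remarks}

\begin{proof}
Take the basis of Lemma~\ref{lemBig}, with data $(x,h)$. Label $X$ as $\{1,\ldots,p\}$ so that the points $c_j=x(j)$ increase. Define $P$ by~\eqref{P}, and put $t_j=h(j)/F(j)$. On $\Omega=X\times[-1,1]$ let
\[
z_\veps(j,y)=c_j+\frac{\veps\,t_jy}{P'(c_j)},\qquad\fre=z_\veps(\Omega).
\]
For small $\veps$ the set $\fre$ consists of $p$ disjoint bands, and
\[
r(z)=\prod_{j=1}^p\Big((z-c_j)^2-\frac{\veps^2t_j^2}{P'(c_j)^2}\Big).
\]

We now choose the anti-bound states. Let $a_0$ be the polynomial of Lemma~\ref{lemCanon} for the weights $w_j=F(j)^2/t_j^2$. It does not depend on $\veps$, so for small $\veps$ it has one zero in each gap. Substitute $z=z_\veps(j,y)$ on the $j$-th band. By~\eqref{canon}, uniformly in $y$,
\begin{align*}
\frac{\sqrt{|r(z)|}}{|a_0(z)|}\,|dz|&=(1+o(1))\frac{\veps^2t_j^2\sqrt{1-y^2}}{|a_0(c_j)P'(c_j)|}\,dy\\
&=(1+o(1))\,\veps^2F(j)^2\sqrt{1-y^2}\,dy.
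\end{align*}
Let $a$ be the positive multiple of $a_0$ that makes $\mu$ a probability measure. As $\veps\to0$, the pull-back of $\mu$ to $\Omega$ converges to the measure
\[
d\rho(j,y)=F(j)^2\,\tfrac2\pi\sqrt{1-y^2}\,dy.
\]

The polynomials $z^i$ and $z^iP(z)/\veps$, $0\le i<p$, have degrees $0,1,\ldots,2p-1$. Composed with $z_\veps$, they converge uniformly on $\Omega$ to
\begin{equation}\label{limits}
c_j^i\qquad\mbox{and}\qquad c_j^i\,t_jy.
\end{equation}
These $2p$ functions are linearly independent in $L^2(\rho)$. Let $Q\in\calP_p$ satisfy $Q(c_j)=1/t_j$, and put $f=QP/\veps$. Then $f\circ z_\veps\to y$ uniformly. In particular, $|f|<2$ on $\fre$ for small $\veps$.

The first family in~\eqref{limits} is orthogonal to all functions of the form $\phi(j)y$. On the space of these functions, the map $\phi(j)y\mapsto F\phi\in\ell^2(X)$ is a constant multiple of an isometry. It sends $y$ to $F$ and $c_j^it_jy$ to $hx^i$. Lemma~\ref{lemStab}(a) therefore gives, uniformly on $\Omega$,
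\[
(S_{p+n}f)(z_\veps(j,y))\to y\,\frac{\Pi_nF(j)}{F(j)},\qquad0\le n\le p.
\]
By~\eqref{big}, one of these limits exceeds $\delta k/4$ in absolute value whenever $j\in X_0$ and $|y|>\delta/2$. The set of such $(j,y)$ has $\rho$-measure at least $1-4/k-2\delta/\pi>1-\delta$. Lemma~\ref{lemStab}(b) now yields~\eqref{gap} for small $\veps$.
\end{proof}

\begin{corollary}\label{corConst}
Let $C_N$ be the least constant such that $\|S_N^*f\|_{L^2(\mu)}\le C_N\|f\|_{L^2(\mu)}$ for all $f$ and all compactly supported absolutely continuous probability measures $\mu$ on $\bbR$. There are absolute constants $c,C>0$ such that, for large $N$,
\[
c\,\frac{\log N}{\log\log N}\le C_N\le C\log N.
\]
\end{corollary}

\begin{proof}
The upper bound is~\eqref{MRmax}. For the lower bound use Theorem~\ref{thmGap} with $\delta=1/2$ and the largest $k$ such that $2k^{6k}\le N$. This gives $C_N\ge k/(16\sqrt2)$.
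\end{proof}

\section{Almost everywhere divergence: partial sums}\label{sDiv}

Let $K$ be $[-2,2]$ or $\partial\bbD$, and write $\|\cdot\|_K$ for the supremum norm. Let $\frM(K)$ be the set of Borel probability measures on $K$ with the weak topology. It is a compact metrizable space.

\begin{theorem}\label{thmDiv}
There is a dense $G_\delta$ subset of $\frM(K)$, consisting of infinitely supported measures, on which the following holds. For every $\mu$ in this set and every sequence $\omega$ satisfying~\eqref{small}, there is a continuous function $f$ on $K$ such that
\[
\sum_n\omega(n)|\hat f(n)|^2<\infty\qquad\mbox{and}\qquad\sup_n|S_nf(x)|=\infty\quad\mbox{for $\mu$-a.e. }x.
\]
\end{theorem}

\begin{remarks}
1. The function $f$ is a uniform limit of polynomials, so $S_nf\to f$ in $L^2(\mu)$. On the circle, $f$ belongs to the disk algebra.

2. A generic measure in $\frM(K)$ is singular continuous and has support $K$, so we may require this of $\mu$ as well.
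\end{remarks}

The proof plants a small copy of the example from Section~\ref{sGap} at every atom of a given measure. Let
\begin{equation}\label{base}
\nu=\sum_{j=1}^M\nu_j\delta_{c_j}\in\frM(K),\qquad\nu_j>0,
\end{equation}
where the $c_j$ are distinct and different from $\pm2$. Such measures are dense in $\frM(K)$. Let $\sigma$ be a probability measure with finite support $Y\subset\bbR$. On $\{1,\ldots,M\}\times Y$ put
\[
z_\veps(j,y)=\begin{cases}c_j+\veps y&\mbox{if }K=[-2,2],\\ c_je^{i\veps y}&\mbox{if }K=\partial\bbD.\end{cases}
\]
For small $\veps$ this is an injective map into $K$. Let $\mu_\veps$ be the image of $\nu\otimes\sigma$ under it. Then $\mu_\veps\to\nu$ as $\veps\to0$. We use $z_\veps$ to identify $L^2(\mu_\veps)$ with the finite-dimensional space $L^2(\nu)\otimes L^2(\sigma)$.

\begin{lemma}\label{lemGraft}
For $0\le n\le|Y|$ we have $S^{\mu_\veps}_{nM}\to I\otimes S_n^\sigma$ as $\veps\to0$.
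\end{lemma}

\begin{proof}
Let $P(z)=\prod_j(z-c_j)$. Then $P(z_\veps(j,y))/\veps\to d_jy$, where $d_j$ is $P'(c_j)$ or $ic_jP'(c_j)$, so $d_j\ne0$. The polynomials $(P(z)/\veps)^lz^s$ with $l<n$ and $s<M$ span $\calP_{nM}$. Composed with $z_\veps$, they converge to $d_j^lc_j^s\,y^l$. These $nM$ functions are linearly independent and span $L^2(\nu)\otimes\calP_n$. Apply Lemma~\ref{lemStab}(a).
\end{proof}

\begin{lemma}\label{lemPeak}
Let $g$ be a function on a finite set $Z\subset K$ with $|g|<2$. Then some polynomial $f$ with $\|f\|_K<3$ agrees with $g$ on $Z$.
\end{lemma}

\begin{proof}
For $x\in Z$ let $\psi_x(z)=1-(z-x)^2/16$ on the interval, and $\psi_x(z)=(1+\bar xz)/2$ on the circle. Then $\psi_x(x)=1$ and $|\psi_x|<1$ on $K\setminus\{x\}$. Let $L_x$ be the Lagrange polynomials of $Z$. The polynomial $\sum_{x}g(x)L_x\psi_x^m$ agrees with $g$ on $Z$, and its norm tends to $\max|g|$ as $m\to\infty$.
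\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDiv}]
For integers $R,l\ge2$, let $\calU_{R,l}$ be the set of $\mu\in\frM(K)$ with the following property. There are integers $k\ge l$ and $l\le N\le k^{7k}$ and a polynomial $f$ such that $\supp\mu$ has at least $N$ points and
\begin{equation}\label{U}
\|f\|_K<3,\qquad\deg f\cdot\|f-S_Nf\|_{L^2(\mu)}^2<1,\qquad\mu\Big\{S_N^*f>\frac k{4R}\Big\}>1-\frac1R.
\end{equation}
By Lemma~\ref{lemStab}, $\calU_{R,l}$ is open.

To see that it is dense, fix $\nu$ as in~\eqref{base}. Choose $k\ge\max\{l,16R\}$ with $k^k\ge2M$. Put $p=k^{6k}$ and $N=2pM$, so that $l\le N\le k^{7k}$. By Theorem~\ref{thmGap} with $\delta=1/R$, and Remark~2 after it, there are a probability measure $\sigma$ with finite support $Y$, $|Y|\ge2p$, and a polynomial $\varphi\in\calP_{2p}$ such that
\begin{equation}\label{model}
|\varphi|<2\ \mbox{ on }Y,\qquad\sigma\Big\{S_{2p}^*\varphi>\frac k{4R}\Big\}>1-\frac1R.
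\end{equation}
Form $\mu_\veps$ from $\nu$ and $\sigma$, and put $g=S_N^{\mu_\veps}(1\otimes\varphi)$. By Lemma~\ref{lemGraft}, $g\to1\otimes\varphi$, and $S_{nM}g\to1\otimes S_n^\sigma\varphi$ for $n\le2p$. So for small $\veps$ we have $|g|<2$ on $\supp\mu_\veps$, and $g$ satisfies the last inequality in~\eqref{U}. Let $f$ be the polynomial of Lemma~\ref{lemPeak} for $Z=\supp\mu_\veps$. It equals $g$ in $L^2(\mu_\veps)$. Hence it has the same partial sums, and $\|f-S_Nf\|_{L^2(\mu_\veps)}=0$. Thus $\mu_\veps\in\calU_{R,l}$ for all small $\veps$.

\smallskip
By Baire's theorem $\bigcap_{R,l}\calU_{R,l}$ is a dense $G_\delta$. Its members have infinite support. Fix such a measure $\mu$ and a sequence $\omega$ as in~\eqref{small}. The continuous functions for which
\[
\|f\|_\omega=\|f\|_K+\Big(\sum_n\omega(n)|\hat f(n)|^2\Big)^{1/2}
\]
is finite form a Banach space. Let $\frB$ be the closure of the polynomials in it. It suffices to show that for each $R\ge2$ the set
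\[
\calV_R=\Big\{f\in\frB:\ \mu\{\sup_n|S_nf|>R\}>1-\tfrac1R\Big\}
\]
is open and dense, since any $f\in\bigcap_R\calV_R$ is then as required.

If $f\in\calV_R$, then $\mu\{S_N^*f>R\}>1-1/R$ for some finite $N$. By Lemma~\ref{lemStab} this persists under small perturbations of $f$. So $\calV_R$ is open.

For fixed $R$ there are arbitrarily large $k$ for which some $N\le k^{7k}$ and some polynomial $f=f_k$ satisfy~\eqref{U}. The function $\log n/\log\log n$ is eventually increasing, and it is at most $7k$ at $n=k^{7k}$. Hence~\eqref{small} gives $\max_{n<N}\omega(n)=o(k^2)$. Also $\omega(n)\le Cn$ for $n\ge1$, and $\hat f_k(n)=0$ for $n>\deg f_k$. The first two inequalities in~\eqref{U} therefore imply
\[
\sum_n\omega(n)|\hat f_k(n)|^2\le9\max_{n<N}\omega(n)+C=o(k^2).
\]
Thus $\|f_k\|_\omega=o(k)$.

Now let $g$ be any polynomial. Then $B=\sup_n\|S_ng\|_K$ is finite. By the last inequality in~\eqref{U},
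\[
g+\frac{4R(R+B)}k\,f_k\in\calV_R,
\]
and these functions converge to $g$ in $\frB$ as $k\to\infty$. So $\calV_R$ is dense.
\end{proof}

\section{Almost everywhere divergence: summation methods}\label{sSum}

Let $(\lambda_{j,n})_{j,n\ge0}$ be real numbers such that
\begin{equation}\label{method}
\mbox{for each $j$, }\ \lambda_{j,n}=0\mbox{ for all large }n;\qquad\mbox{for each $n$, }\ \lim_{j\to\infty}\lambda_{j,n}=1.
\end{equation}
The corresponding means are $T_jf=\sum_n\lambda_{j,n}\hat f(n)p_n$. Examples are the Ces\`aro means of any positive order and any subsequence of the partial sums.

\begin{theorem}\label{thmSum}
Assume~\eqref{method}. There is a dense $G_\delta$ set of infinitely supported measures $\mu\in\frM(K)$, for each of which some continuous function $f$ on $K$ satisfies
\[
\sup_j|T_jf(x)|=\infty\quad\mbox{for $\mu$-a.e. }x.
\]
\end{theorem}

\begin{remark}
Abel summation fails too. Take $T_j=S_{2^j}$ and let $A_jf=\sum_ne^{-n/2^j}\hat f(n)p_n$. The sum $\sum_j|1_{n<2^j}-e^{-n/2^j}|^2$ is bounded in $n$, so $\sum_j\|T_jf-A_jf\|_{L^2(\mu)}^2<\infty$. Hence $T_jf-A_jf\to0$ almost everywhere, and $A_jf$ is unbounded almost everywhere.
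\end{remark}

\begin{proof}
For an integer $R\ge2$, let $\calU_R$ be the set of $\mu$ with the following property. There are a finite set $J$, an integer $N\ge R$ with $\lambda_{j,n}=0$ for $j\in J$ and $n\ge N$, and a polynomial $f$, such that $\supp\mu$ has at least $N$ points and
\begin{equation}\label{U2}
\|f\|_K<3,\qquad\mu\Big\{\max_{j\in J}|T_jf|>R\Big\}>1-\frac1R.
\end{equation}
This set is open by Lemma~\ref{lemStab}. We show that it is dense. The idea is to insert point masses that spread the relevant coefficients so far apart that the means act as partial sums.

Fix $\nu$ as in~\eqref{base}. By~\eqref{model} with large $k$, there are a probability measure $\sigma$ supported on a set $Y$ of $L\ge R$ points and a function $\varphi$ on $Y$, $|\varphi|<2$, such that
\[
Y_0=\{y\in Y:S_L^*\varphi(y)>R+1\}\quad\mbox{has}\quad\sigma(Y_0)>1-1/R.
\]
Put $m_0=\frac12\min_j\nu_j\cdot\min_{y\in Y}\sigma\{y\}$ and $\theta=\sqrt{m_0}/6$. Let $n_0=0$. For $s=1,\ldots,L$ use~\eqref{method} to choose first $j_s$, and then $n_s>n_{s-1}$, so that
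\begin{equation}\label{rows}
|\lambda_{j_s,n}-1|\le\theta\ \mbox{ for }n<M(n_{s-1}+1),\qquad\lambda_{j_s,n}=0\ \mbox{ for }n\ge Mn_s.
\end{equation}
Let $\Lambda=1+\max_{s,n}|\lambda_{j_s,n}|$.

Let $(u_s)_{s<L}$ be the polynomial basis on $Y$ that corresponds to $\sigma$. Enlarge $Y$ to a set $Y'$ of $n_L$ points, and extend $\varphi$ and the $u_s$ by zero. Consider the basis on $Y'$ that has $u_s$ in position $n_s$ for $s<L$, and the unit vectors of the new points in the other positions. It is admissible by repeated use of Lemma~\ref{lemOps}(c). Its $n$-th projection sends $u_0\varphi$ to $u_0S_s^\sigma\varphi$ whenever $n_{s-1}<n\le n_s$.

Approximate this basis by a polynomial basis $(u_n')$. Let $\sigma'$ be the corresponding measure, and identify its support with $Y'$. Since $n_0=0$, the vector $u_0'$ is close to $u_0$. Hence $u_0'S_n^{\sigma'}\varphi$ is close to $u_0S_s^\sigma\varphi$ for $n_{s-1}<n\le n_s$. If the approximation is good enough, then $\sigma'\{y\}\ge\frac12\sigma\{y\}$ for $y\in Y$, $\sigma'(Y_0)>1-1/R$, and for $1\le s\le L$,
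\begin{equation}\label{spread}
|S^{\sigma'}_{n_s}\varphi-S_s^\sigma\varphi|<\tfrac12\ \mbox{ on }Y,\qquad\Lambda\,\|S^{\sigma'}_{n_s}\varphi-S^{\sigma'}_{n_{s-1}+1}\varphi\|_{L^2(\sigma')}<\theta.
\end{equation}

Now form $\mu_\veps$ from $\nu$ and $\sigma'$. It has $N=Mn_L$ atoms. By Lemma~\ref{lemPeak} there is a polynomial $f$ with $\|f\|_K<3$ that equals $1\otimes\varphi$ on them. For small $\veps$, Lemma~\ref{lemGraft} and~\eqref{spread} give
\[
|S_{Mn_s}f-1\otimes S_s^\sigma\varphi|<\tfrac12\ \mbox{ at the atoms over }Y,\qquad\Lambda\,\|S_{Mn_s}f-S_{M(n_{s-1}+1)}f\|_{L^2(\mu_\veps)}<\theta.
\]
The second inequality and~\eqref{rows} imply
\[
\|T_{j_s}f-S_{Mn_s}f\|_{L^2(\mu_\veps)}\le\theta\|f\|_{L^2(\mu_\veps)}+\theta\le3\theta.
\]
Each atom over $Y$ has mass at least $m_0$, so there $|T_{j_s}f-S_{Mn_s}f|\le3\theta/\sqrt{m_0}=\frac12$. It follows that $\max_s|T_{j_s}f|>R$ at all atoms over $Y_0$. Thus $\mu_\veps\in\calU_R$ for small $\veps$, and $\calU_R$ is dense.

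\smallskip
Let $\mu\in\bigcap_R\calU_R$, and work in the closure of the polynomials in $C(K)$. As in Section~\ref{sDiv}, the set of $f$ with $\mu\{\sup_j|T_jf|>R\}>1-1/R$ is open. It is also dense. Indeed, for a polynomial $g$ the number $B=\sup_j\|T_jg\|_K$ is finite by~\eqref{method}. If $f$ satisfies~\eqref{U2} with $R'\ge R$ in place of $R$, then $g+(R+B)f/R'$ belongs to the set, and it tends to $g$ as $R'\to\infty$. Baire's theorem completes the proof.
\end{proof}

\section{An application to smooth weights}\label{sApp}

Let $\frW$ be the set of nonnegative functions $w\in C^\infty(\bbR)$ that vanish outside $[-2,2]$. With the $C^\infty$ topology it is a complete metrizable space. We identify $w$ with the measure $w(x)\,dx$. Its total mass does not affect $S_n$.

\begin{theorem}\label{thmSmooth}
There is a dense $G_\delta$ set of weights $w\in\frW$ that are positive on $(-2,2)$ and for which no constant $C$ satisfies
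\[
w\Big\{\sup_n|S_nf|>t\Big\}\le\frac C{t^2}\,\|f\|^2_{L^2(w)}\quad\mbox{for all }t>0\mbox{ and all }f\in C[-2,2].
\]
\end{theorem}

We need a version of Lemma~\ref{lemGraft} in which the base measure is absolutely continuous. Let $w_0\in\frW$ be nonzero and supported in $[-2,x_0-d]$, where $x_0<2$ and $d>0$. Let $\sigma$ be a probability measure with a smooth compactly supported density, and let $\sigma_\veps$ be its image under $y\mapsto x_0+\veps y$. For an integer $A\ge1$ put
\[
w_\veps=w_0+\veps^{2A}\sigma_\veps.
\]
For small $\veps$ we have $w_\veps\in\frW$, and the map $f\mapsto(f,\ \veps^Af(x_0+\veps\,\cdot))$ identifies $L^2(w_\veps)$ isometrically with $L^2(w_0)\oplus L^2(\sigma)$.

\begin{lemma}\label{lemTunnel}
For every $q\ge1$ there are integers $n=n(\veps)$ such that $S_n^{w_\veps}(0,\varphi)\to(0,S_q^\sigma\varphi)$ as $\veps\to0$, for all $\varphi\in L^2(\sigma)$.
\end{lemma}

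\begin{proof}
Let $p_i$ be the orthonormal polynomials of $w_0$, and put $\kappa_n=(\sum_{i<n}p_i(x_0)^2)^{1/2}$. This is the norm of evaluation at $x_0$ on $\calP_n\subset L^2(w_0)$. We need three facts about it.

First, $\kappa_n$ grows at least exponentially, as the test polynomials $(z+2)^{n-1}$ show.

Second, $\kappa_{n+1}\le C\kappa_n$. By Dombrowski's theorem~\cite{Dom}, a bounded Jacobi matrix with nonempty absolutely continuous spectrum has off-diagonal entries bounded away from zero. So the bound follows from the three-term recurrence.

Third, the zeros of $p_i$ lie at distance at least $d$ from $x_0$. Hence $|p_i(z)|\le e^{1/d}|p_i(x_0)|$ for $i<n$ and complex $z$ with $|z-x_0|\le1/n$. Therefore
\begin{equation}\label{disk}
|Q(z)|\le e^{1/d}\kappa_n\|Q\|_{L^2(w_0)}\quad\mbox{for }Q\in\calP_n,\ |z-x_0|\le1/n.
\end{equation}

Let $n$ be the least integer with $\kappa_n\ge\veps^{-A-q+1/2}$. Then $n\to\infty$ and $n=O(\log(1/\veps))$. Both $\kappa_n$ and $\kappa_{n-q}$ are comparable to $\veps^{-A-q+1/2}$.

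Let $Q\in\calP_n$. By~\eqref{disk} and Cauchy's estimates, for $y\in\supp\sigma$ the function $\veps^AQ(x_0+\veps y)$ differs from its Taylor polynomial of degree $q-1$ by at most
\[
C\veps^A(n\veps)^q\kappa_n\|Q\|_{L^2(w_0)}=O(n^q\veps^{1/2})\|Q\|_{L^2(w_\veps)}.
\]
Consequently $S_n^{w_\veps}(0,\varphi)\to0$ if $\varphi$ is orthogonal to $\calP_q$ in $L^2(\sigma)$.

It remains to consider $\varphi\in\calP_q$. Put $D=\kappa_{n-q}^{-2}\sum_{i<n-q}p_i(x_0)p_i$. Then $D(x_0)=1$ and $\|D\|_{L^2(w_0)}=1/\kappa_{n-q}$. By~\eqref{disk} and Cauchy's estimates, $D=1+O(n\veps)$ on $\supp\sigma_\veps$. The polynomial
\[
Q(z)=\veps^{-A}\varphi\Big(\frac{z-x_0}\veps\Big)D(z)
\]
belongs to $\calP_n$, and $\|Q\|_{L^2(w_0)}\le C\veps^{-A-q+1}/\kappa_{n-q}=O(\veps^{1/2})$. So $Q\to(0,\varphi)$, and hence $S_n^{w_\veps}(0,\varphi)\to(0,\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSmooth}]
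For an integer $R\ge1$, let $\calW_R$ be the set of nonzero $w\in\frW$ such that
\[
t^2\,w\{S_N^*f>t\}>R\,\|f\|_{L^2(w)}^2
\]
for some $N$, some $t>0$ and some $f\in C[-2,2]$. It is open by Lemma~\ref{lemStab}.

Every member of $\frW$ vanishes to infinite order at $2$. So the weights $w_0$ considered above are dense in $\frW$. Fix such a $w_0$ and a neighbourhood of it. If $A$ is large, then $w_\veps$ lies in this neighbourhood for all small $\veps$.

Choose $k\ge32$ with $k^2>512R$, and put $p=k^{6k}$. By Theorem~\ref{thmGap} with $\delta=1/2$, and Remark~2 after it, we can choose the smooth measure $\sigma$ and a polynomial $\varphi$ so that
\[
\|\varphi\|_{L^2(\sigma)}<2,\qquad\sigma\{S_{2p}^*\varphi>k/8\}>\tfrac12.
\]
Let $f$ be a continuous function that vanishes on $\supp w_0$ and equals $\varphi((x-x_0)/\veps)$ on $\supp\sigma_\veps$. Then $\|f\|^2_{L^2(w_\veps)}<4\veps^{2A}$. Apply Lemma~\ref{lemTunnel} with $q=1,\ldots,2p$. Convergence in $L^2(\sigma)$ implies convergence in measure, so for small $\veps$ there is an $N$ with
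\[
w_\veps\{S_N^*f>k/8\}>\tfrac12\veps^{2A}.
\]
Thus $w_\veps\in\calW_R$, and $\calW_R$ is dense.

For each $R$, the weights that are positive on $[-2+1/R,2-1/R]$ also form an open dense subset of $\frW$. The intersection of all these sets and all the $\calW_R$ is the required $G_\delta$.
\end{proof}

\end{document}
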